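# Deformations of Higher Chow Cycles on K3 and Abelian Surfaces

Claude

*Autonomous unpublished manuscript*

*Mathematics Subject Classification* 14C25 (14J28, 19E15)

## Contents

1. Introduction
2. Notations and Conventions
3. Background
4. Deforming Higher Chow Cycles
5. Application to Normal Functions

## 1 Introduction

It is an old problem to decide whether an algebraic cycle survives when the variety carrying it is deformed. For divisors the answer is classical. In higher codimension the problem divides into a formal part and an algebraisation part, and no general method is known for the second (see the introduction of [BEK]). In this paper we settle the deformation problem for the higher Chow group $CH^2(X,1)$ of a K3 or abelian surface over $\overline{\mathbb Q}$.

An element of $CH^2(X,1)$ is represented by a sum $\sum (C_i,f_i)$, where the $C_i$ are curves on $X$ and the $f_i$ are rational functions on them whose divisors add up to zero. For example, a line bundle $L$ and a nonzero constant $a$ give a class $L\otimes a$. If $X$ is a K3 surface over $\overline{\mathbb Q}$ there is no formal obstruction to deforming such classes along a curve: by Bloch's calculation [Bl] the successive obstructions lie in $H^2(X,\Omega^1_X)=0$. This does not say that the curves and functions can be moved, and for a given representative that may be impossible. We prove that it is always possible after changing the representative.

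**Theorem 1.0.1**
*Let $\mathcal X\to S$ be a smooth projective family of K3 surfaces over a smooth variety over $\overline{\mathbb Q}$, let $s\in S(\overline{\mathbb Q})$, and let $\xi\in CH^2(\mathcal X_s,1)$. Then there are an étale neighbourhood $S'$ of $s$ and a class*
$$\Xi\in CH^2(\mathcal X_{S'},1)$$
*whose restriction to $\mathcal X_s$ is $\xi$. The same holds with rational coefficients for abelian schemes of relative dimension two.*

The Picard number is allowed to drop in the family, so the curves originally supporting $\xi$ need not deform at all. For instance, the classes on a product of two elliptic curves obtained from modular curves by the construction of Beilinson [Bei] and Flach [Flach] deform, up to a multiple, to the general principally polarised abelian surface. We show in Section 5.3 that the theorem fails over $\mathbb C$, and for surfaces of degree at least five in $\mathbb P^3$.

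Many particular families of classes are known. We mention those of Collino [Col], Müller-Stach [MS], Sato [Sato], and Ma and Sato [MaS]. Chen and Lewis [CL] construct classes on a general K3 surface by deforming suitable rational curves on a special one, and specialisation maps for higher Chow groups are studied in [dA]. We know of no earlier result which deforms an arbitrary class. The nearest statement of that kind is the theorem of Kollár and Tian [KT] on specialisation of one-cycles, modulo algebraic equivalence, on separably rationally connected varieties.

The proof starts from the fact that a curve of genus $g$ on a K3 surface has $g$ moduli, while a divisor of degree zero on it is principal under $g$ conditions. Deforming $\sum(C_i,f_i)$ therefore amounts to solving a square system of equations, whose Jacobian matrix may be singular. Three curves through one point give a representative of the *zero* class whose Jacobian matrix has rank one. We find enough triple points to make the total matrix invertible by constructing infinitesimally rigid configurations of curves.

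These configurations come from von Staudt's constructions of sums and products, as in the universality theorems of Mnëv [Mn] and Vakil [Vak]. They are rigid because $\overline{\mathbb Q}$ has no nonzero derivations. The relevance of derivations of the ground field to deformations of cycles was brought out by Green and Griffiths [GG]. Attaching curves to remove obstructions is a standard technique, used for example in [KT]. Adding a large multiple of a nondegenerate class is familiar from Noether–Lefschetz theory (see [Voi]).

The construction also controls the deformation to any finite order. Let $\omega$ be a relative $2$-form which is nonzero on $\mathcal X_s$. If $\Xi$ restricts to zero on $\mathcal X_s$, then pairing its regulator with $\omega$ gives a germ $\rho(\Xi)$ of holomorphic function at $s$. Griffiths transversality forces $\rho(\Xi)$ to vanish to order at least two. Our second theorem says that every finite jet with this property and with algebraic coefficients occurs.

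**Theorem 1.0.2**
*Let $\mathcal X\to S$ be a family of polarised K3 surfaces over $\overline{\mathbb Q}$ which is complete at $s$, and let $\mathfrak m$ be the maximal ideal of $\widehat{\mathcal O}_{S,s}$. For every $\varphi\in\mathfrak m^2$ and every $n$ there are an étale neighbourhood $S'$ of $s$ and a class $\Xi\in CH^2(\mathcal X_{S'},1)\otimes\mathbb Q$, restricting to zero on $\mathcal X_s$, such that*
$$\rho(\Xi)\equiv\varphi \bmod \mathfrak m^n.$$

Complete families are defined in Section 2, and $\rho$ in Section 3.2.

## 2 Notations and Conventions

Put $k=\overline{\mathbb Q}$, and fix an embedding of $k$ in $\mathbb C$. We also fix a prime $p$ and an extension to $k$ of the $p$-adic absolute value. We write $k[\epsilon]$ for the dual numbers. Étale neighbourhoods are pointed, and we shrink them without comment.

Unless we say otherwise, $\mathcal X\to S$ is a smooth projective family of K3 surfaces over a smooth $k$-variety, $s\in S(k)$, and $X=\mathcal X_s$. We take $\mathcal O(1)$ to be the square of a relatively very ample line bundle. It embeds $X$ in $\mathbb P^r$ by a complete linear system. With this choice, a general hyperplane section through two given points is smooth and has general tangent direction at each of them. We fix a nowhere vanishing relative $2$-form $\omega$.

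The family is *complete* at $s$ if the Kodaira–Spencer map identifies $T_sS$ with the subspace of $H^1(X,T_X)$ which preserves the polarisation.

Let $C\subset X$ be a smooth member of $|\mathcal O(n)|$, with normal bundle $N_C$. Since $H^1(X,\mathcal O_X)=0$, the tangent space of $|\mathcal O(n)|$ at $C$ is $H^0(C,N_C)$. The map $v\mapsto\omega(v,\cdot)$ identifies $N_C$ with $\Omega^1_C$, so Serre duality gives
$$H^1(C,\mathcal O_C)=H^0(C,N_C)^\vee. \tag{1}$$

## 3 Background

### 3.1 Higher Chow cycles

For a smooth variety $Y$, the group $CH^2(Y,1)$ is the homology of the Gersten complex
$$K_2(k(Y))\longrightarrow\bigoplus_{Z}k(Z)^\times\longrightarrow Z^2(Y).$$
Here $Z$ runs over the prime divisors of $Y$, the first map is the tame symbol, and the second takes divisors. If $C$ is a reduced divisor and $f$ is a rational function on $C$, nonzero on every component, we write $(C,f)$ for the corresponding element of the middle term.

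We shall restrict classes to fibres only in the following situation. Let $\mathcal C_i\subset\mathcal X$ be divisors which are smooth over $S$. Let $F_i$ be rational functions on them whose divisors are combinations of sections over $S$ and add up to zero. Then
$$\Big(\sum(\mathcal C_i,F_i)\Big)\Big|_X=\sum(\mathcal C_{i,s},F_i|_{\mathcal C_{i,s}}). \tag{2}$$
Indeed, this holds away from the sections, where the $F_i$ are units. The Gersten complex shows that restriction to the complement of finitely many points of $X$ is injective on $CH^2(X,1)$.

### 3.2 The regulator

This subsection is used only in Section 5. For the facts recalled here see [Lev], [MS] and [MaS].

For a complex K3 surface $Y$ the regulator is a homomorphism
$$\nu:CH^2(Y,1)\longrightarrow (F^1H^2(Y,\mathbb C))^\vee/H_2(Y,\mathbb Z).$$
It sends $L\otimes a$ to $\pm(2\pi i)^{-1}\log(a)\,c_1(L)$.

Let $\xi=\sum(C_i,f_i)$ with the $C_i$ smooth. Let $\alpha_i$ be the inverse image under $f_i$ of a general ray from $\infty$ to $0$, so that $\partial\alpha_i=\mathrm{div}(f_i)$. Levine's formula says that
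$$\langle\nu(\xi),\omega\rangle\equiv\int_\Gamma\omega \quad\text{modulo periods},\qquad\text{where }\ \partial\Gamma=\sum\alpha_i. \tag{3}$$

A class $\Xi$ on the total space of a smooth projective family gives a holomorphic section of the family of targets. Its local lifts $\tilde\nu$ to $(F^1H^2)^\vee$ satisfy Griffiths transversality, which here takes the form
$$d\langle\tilde\nu,\omega\rangle=\langle\tilde\nu,\nabla\omega\rangle. \tag{4}$$
If $\Xi$ restricts to zero at $s$, there is a unique lift with $\tilde\nu(s)=0$, and we define
$$\rho(\Xi)=\langle\tilde\nu,\omega\rangle.$$
By (4) this germ vanishes to order at least two. We extend $\rho$ to rational coefficients by linearity.

### 3.3 A moving lemma

We first replace the curves supporting a class by smooth curves which deform with the polarised surface. The argument is a local version of the reduction of degrees of Bass and Tate [BT].

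**Lemma 3.3.1** *Every element of $CH^2(X,1)$ has a representative $\sum(C_i,f_i)$ in which each $C_i$ is a smooth member of some $|\mathcal O(n_i)|$.*

*Proof:* We show that any single term $(C,f)$ is congruent to such a sum modulo tame symbols. By adding a general residual curve, on which we put $f=1$, we may suppose that $C$ is a reduced member of some $|\mathcal O(n)|$.

Let $E$ be the singular locus of $C$. For each $P\in E$ choose a smooth hyperplane section $\Lambda_P$ which passes through $P$, misses the rest of $E$, and is not a component of $C$. Keep $E$ and the $\Lambda_P$ fixed. We prove the assertion for all reduced hypersurface sections $C$ which are smooth outside $E$ and contain no $\Lambda_P$, by induction on
$$m(C)=\max_{P\in E}\,i_P(C,\Lambda_P),$$
where $i_P$ is the intersection multiplicity. If $E$ is empty or $m(C)\le1$ then $C$ is smooth. Suppose that $m(C)\ge2$.

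Let $x_P$ be the quotient of an equation of $\Lambda_P$ by a general linear form, and complete it to local coordinates $x_P,y$ at $P$. If $P\in C$, then $\widehat{\mathcal O}_{C,P}$ is free over $k[[x_P]]$ on the $y^j$ with $0\le j<i_P(C,\Lambda_P)$. Its total ring of fractions is obtained by inverting $x_P$. Hence $f$ is $x_P^{e_P}$ times a combination of these $y^j$ whose coefficients lie in $k[[x_P]]$ and are not all divisible by $x_P$. Put
$$f'=f\prod_{P\in E\cap C}x_P^{-e_P}.$$
At each $P\in E\cap C$ the function $f'$ is regular. It is the restriction of an element $a_P\in\widehat{\mathcal O}_{X,P}$ with
$$i_P(a_P,\Lambda_P)<i_P(C,\Lambda_P).$$

The polar divisor of $f'$ lies in the smooth locus of $C$, so it is a curvilinear subscheme of $X$. For $N$ large choose $b\in H^0(X,\mathcal O(N))$ vanishing on it, such that $\mathrm{div}(b)$ is smooth, misses $E$, and has no component in common with $C$. Then $f'b$ is a section of $\mathcal O_C(N)$, and it extends to $a\in H^0(X,\mathcal O(N))$.

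If $c$ is an equation of $C$, we may change $a$ by $ch$ for any $h\in H^0(X,\mathcal O(N-n))$. For $N$ large we can thus arrange that $a/b$ agrees with $a_P$ to order $m(C)$ at each $P\in E\cap C$, and that $a$ is nonzero on the rest of $E$. Take $h$ general subject to these conditions. By Bertini's theorem $C'=\mathrm{div}(a)$ is smooth outside $C\cup E$. It is also smooth at each of the finitely many zeros $Q\notin E$ of $f'b$, since changing $h$ changes $da(Q)$ by an arbitrary multiple of $dc(Q)\ne0$. So $C'$ is a curve of the kind under consideration, and $m(C')<m(C)$.

The function $F=(a/b)\prod x_P^{e_P}$ restricts to $f$ on $C$. Let $c'$ be a general section of $\mathcal O(n)$. The tame symbol of $\{F,c/c'\}$ expresses $(C,f)$ as a sum of one term on $C'$ and terms on smooth hypersurface sections. The induction hypothesis applies to $C'$. $\square$

## 4 Deforming Higher Chow Cycles

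### 4.1 Graphs of curves

Let $C_1,\dots,C_N$ be smooth hypersurface sections of $X$, not necessarily distinct. Let $B\to S$ be the product of their relative linear systems. It is smooth over $S$, and the given curves define a point $b_0$ above $s$. Near $b_0$ we have smooth universal curves $\mathcal C_i\subset\mathcal X_B$ and an abelian scheme
$$J=\prod_i\mathrm{Pic}^0(\mathcal C_i/B).$$
The relative tangent space of $B/S$ at $b_0$ is
$$T=\bigoplus_iH^0(C_i,N_{C_i}),$$
and by (1) the Lie algebra of $J_{b_0}$ is $T^\vee$.

An *edge* from $i$ to $j$ is a triple $e=(P;i,j)$, where $C_i$ and $C_j$ meet transversally at $P$. On an étale neighbourhood of $b_0$ the point $P$ extends to a section $P_e$ of $\mathcal C_i\cap\mathcal C_j$. To an integral combination $\gamma=\sum m_ee$ we attach the divisors
$$D_i(\gamma)=\sum_{e\text{ from }i}m_eP_e-\sum_{e\text{ to }i}m_eP_e$$
on the $\mathcal C_i$. Their sum is zero as a cycle on the family of surfaces.

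Call $\gamma$ *principal* if each $D_i(\gamma)$ restricts to a principal divisor on $C_i$. The classes of the $D_i(\gamma)$ then give a section $\sigma_\gamma$ of $J$ which vanishes at $b_0$. Its derivative along the fibre of $B\to S$ is a linear map
$$h_\gamma:T\longrightarrow T^\vee.$$
Both $\sigma_\gamma$ and $h_\gamma$ are additive in $\gamma$.

**Proposition 4.1.1**
*Suppose that $\gamma$ is principal and that $h_\gamma$ is invertible. Choose functions $f_i$ on $C_i$ with divisors $D_i(\gamma)|_{C_i}$. Then the zero scheme $S'$ of $\sigma_\gamma$ is étale over $S$ at $b_0$, and there is a class*
$$\Xi=\sum(\mathcal C_i,F_i)\in CH^2(\mathcal X_{S'},1),\qquad \mathrm{div}(F_i)=D_i(\gamma),$$
*which restricts to $\sum(C_i,f_i)$.*

*Proof:* The first assertion is the Jacobian criterion. Over $S'$ the line bundle $\mathcal O(D_i(\gamma))$ is pulled back from the base, so it is trivial after shrinking $S'$. Thus $D_i(\gamma)=\mathrm{div}(F_i)$ for some $F_i$. Multiplying $F_i$ by a constant, we may suppose that it restricts to $f_i$. Now apply (2). $\square$

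### 4.2 Triple points

A *triple point* $t$ consists of a point $P\in X$ and three of the curves, say $C_1,C_2,C_3$, which pass through $P$ and are pairwise transversal there. Put
$$\gamma_t=(P;1,2)+(P;2,3)+(P;3,1),$$
and write $P_{12},P_{23},P_{31}$ for the three sections. The nonzero divisors attached to $\gamma_t$ are
$$D_1=P_{12}-P_{31},\qquad D_2=P_{23}-P_{12},\qquad D_3=P_{31}-P_{23}.$$
All of them restrict to zero at $b_0$. In particular $\gamma_t$ is principal.

Choose nonzero vectors $\theta_i$ tangent to $C_i$ at $P$ with $\theta_1+\theta_2+\theta_3=0$. Then
$$c_t=\omega(\theta_1,\theta_2)=\omega(\theta_2,\theta_3)=\omega(\theta_3,\theta_1)$$
is nonzero. Define $\ell_t\in T^\vee$ by
$$\ell_t(v)=\sum_{i=1}^3\omega(v_i(P),\theta_i).$$

**Lemma 4.2.1** *We have $\ell_t(v)=0$ if and only if a single vector of $T_PX$ induces all three normal vectors $v_i(P)$. Moreover*
$$h_{\gamma_t}(v)=c_t^{-1}\ell_t(v)\,\ell_t.$$

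*Proof:* Put $a_i=\omega(v_i(P),\theta_i)$. When the curves move in the direction $v$, the point $P_{ij}$ moves by the unique vector $\eta_{ij}$ with $\omega(\eta_{ij},\theta_i)=a_i$ and $\omega(\eta_{ij},\theta_j)=a_j$. Thus $\eta_{12}-\eta_{31}$ is a multiple of $\theta_1$, and
$$\omega(\eta_{12}-\eta_{31},\theta_2)=a_2+(a_1+a_3)=\ell_t(v).$$
Hence $\eta_{12}-\eta_{31}=c_t^{-1}\ell_t(v)\theta_1$, and similarly after cyclic permutation. This proves the first assertion.

The derivative of the class of $D_1$ is the functional on $H^0(C_1,\Omega^1)$ given by evaluation on $\eta_{12}-\eta_{31}$. Under (1) it is
$$v_1'\longmapsto c_t^{-1}\ell_t(v)\,\omega(v_1'(P),\theta_1).$$
Adding the three contributions gives the formula. $\square$

### 4.3 Rigid configurations

Throughout this subsection we assume that the Kodaira–Spencer map at $s$ is injective. This includes the case $S=\mathrm{Spec}\,k$, which is all that Theorem 1.0.1 requires. The general case is needed for Theorem 1.0.2.

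Let $R$ be the henselisation of $\mathcal O_{S,s}$, and denote reduction to $k$ by a bar. In this subsection a *point* is an element of $\mathcal X(R)$, and a *curve* is a hypersurface section of $\mathcal X_R$ which is smooth over $R$. Equality and incidence are meant over $R$. Transversality and linear independence are tested on the closed fibre. A *triple point over $R$* is a point together with three curves which contain it and are pairwise transversal there. The space $T$ and the forms $\ell_t$ are those attached to the reductions.

**Proposition 4.3.1**
*Every finite set of curves is contained in a finite set of curves for which the forms $\ell_t$, as $t$ runs over the triple points over $R$, span $T^\vee$.*

We need some preparation. A *configuration* $\Sigma$ is a set of points and curves. A *motion* of $\Sigma$ assigns a vector $\eta_P\in T_{\bar P}X$ to each point and a section $v_C\in H^0(\bar C,N_{\bar C})$ to each curve, so that $\eta_P$ induces $v_C(\bar P)$ whenever $P$ lies on $C$.

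A point is *determined* by $\Sigma$ if it lies on two curves of $\Sigma$ which are transversal there. A curve $C$ is *determined* by $\Sigma$ if no nonzero section of $N_{\bar C}$ vanishes at the reductions of all the points of $\Sigma$ on $C$. For a hyperplane section it suffices that $r$ of these points be independent. The *closure* of $\Sigma$ is obtained by repeatedly adjoining all determined points and curves.

**Lemma 4.3.2** *Let $\Sigma_0$ be a finite configuration. If every motion of its closure vanishes on $\Sigma_0$, then some finite configuration containing $\Sigma_0$ has no nonzero motion.*

*Proof:* The ring $R$ is countable. So the closure is the union of a chain $\Sigma_0\subset\Sigma_1\subset\cdots$ in which each step adjoins one determined element. Motions of $\Sigma_n$ restrict injectively to $\Sigma_0$. Their images form a decreasing sequence of finite dimensional spaces, which stabilises. An element of the stable image extends uniquely to every $\Sigma_n$, hence to the closure, and is therefore zero. $\square$

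We now set up von Staudt's constructions. They are carried out $p$-adically close to a coordinate simplex, so that all the curves involved are smooth.

Choose points $e_0,\dots,e_r$ with general reductions, and homogeneous coordinates $Z_0,\dots,Z_r$ having them as vertices. Then the hyperplane sections $Z_i=0$ are smooth, and any two are transversal at their common vertices. Indeed, each of these conditions is open on $X^{r+1}$. Each is nonempty, because a general linear subspace of codimension one or two is transversal to $X$ and is spanned by points of $X$.

Let $R^\circ$ be the ring of those $a\in R$ for which $\bar a$ is $p$-adically integral. Let $q$ be a large power of $p$, and put
$$u_1=\frac{Z_1}{qZ_0},\qquad u_j=\frac{Z_j}{q^2Z_0}\quad(2\le j\le r).$$
For $a\in R^\circ$, $1\le i\le r$ and $2\le j\le r$, consider the hyperplane sections
$$V_i(a):\ u_i=a,\qquad M_j(a):\ u_j=au_1,\qquad W_j(a):\ u_j=u_1+a.$$
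Their homogeneous equations are
$$Z_1=qaZ_0,\qquad Z_j=q^2aZ_0,\qquad Z_j=qaZ_1,\qquad Z_j=qZ_1+q^2aZ_0.$$
As $q$ tends to $0$ $p$-adically, their reductions tend to coordinate hyperplanes, uniformly in $a$. So all of them are smooth once $q$ is a sufficiently large power of $p$.

The functions $Z_1/Z_0,Z_j/Z_0$ are local coordinates at $\bar e_0$, and $Z_0/Z_1,Z_j/Z_1$ are local coordinates at $\bar e_1$. Enlarging $q$ if necessary, the $p$-adic inverse function theorem and the henselian property of $R$ provide:

- for all $a,b\in R^\circ$, a point $P_j(a,b)$ at which $(u_1,u_j)=(a,b)$ and $(u_1,u_j)$ is étale;
- a point $Q_j$ at which $Z_0=0$, $Z_j=qZ_1$, and $Z_1$ is a unit.

The reductions of these points are defined over $k$, being isolated solutions of equations over $k$. Note that $Q_j$ lies on every $W_j(a)$.

A motion of a configuration gives a first order deformation of its points and hyperplanes in $\mathbb P^r$ which preserves their incidences. We may transform this deformation by any $g\in PGL_{r+1}(k[\epsilon])$ with $g\equiv1\bmod\epsilon$.

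**Lemma 4.3.3** *Let $\Sigma$ be a configuration which is equal to its closure and contains the $e_i$, the $Q_j$, the $M_j(1)$, and $V_1(0)$, $V_1(\pm1)$. Put*
$$R_\Sigma=\{a\in R^\circ: V_1(a)\in\Sigma\}.$$
*Then $R_\Sigma$ is a ring, and $\Sigma$ contains $V_i(a)$ for all $i$ and all $a\in R_\Sigma$.*

*For every motion of $\Sigma$ there are a transformation $g$ as above and a derivation $\delta:R_\Sigma\to k$ with the following property. After applying $g$, the deformed hyperplanes $V_i(a)$ and $M_j(1)$ are*
$$u_i=\bar a+\epsilon\,\delta(a)\qquad\text{and}\qquad u_j=u_1.$$

*Proof:* The hyperplane $V_i(a)$ contains the $r-1$ vertices other than $e_0$ and $e_i$. So it is determined by them and any one of its points at which $Z_0$ is a unit. Using $M_j(1)$ and the point $P_j(a,a)$, we see that $V_1(a)\in\Sigma$ if and only if $V_j(a)\in\Sigma$.

Let $a,b\in R_\Sigma$. Then $P_j(a,b)\in\Sigma$. The curve $M_j(a)$ is determined by $r-1$ vertices and $P_j(1,a)$. The curve $W_j(a)$ is determined by $r-2$ vertices, $Q_j$ and $P_j(0,a)$. Intersecting these two curves with $V_1(b)$ gives the points $P_j(b,ab)$ and $P_j(b,a+b)$, which determine $V_j(ab)$ and $V_j(a+b)$. Hence $R_\Sigma$ is a ring.

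Given a motion, choose $g$ so that the vertices become stationary. Then $V_i(a)$ moves to $u_i=\bar a+\epsilon\delta_i(a)$ for some function $\delta_i$ with $\delta_i(0)=0$. By changing $g$ by a diagonal matrix we also arrange that $\delta_i(1)=0$. Likewise $M_j(a)$ moves to $u_j=(\bar a+\epsilon\mu_j(a))u_1$. The incidences at $P_j(b,ab)$ give
$$\delta_j(ab)=\mu_j(a)\,\bar b+\bar a\,\delta_1(b).$$
Taking $b=1$ shows that $\mu_j=\delta_j$. Taking $a=1$ then shows that $\delta_j=\delta_1$. So all these functions are equal to a single function $\delta$, which satisfies the Leibniz rule.

It remains to prove additivity. The hyperplane $W_j(a)$ moves to one of the form
$$u_j=(1+\epsilon\kappa(a))u_1+\bar a+\epsilon\kappa'(a).$$
The incidences at $P_j(0,a)$ give $\kappa'(a)=\delta(a)$, and those at $P_j(b,a+b)$ then give
$$\delta(a+b)=\delta(a)+\delta(b)+\kappa(a)\,\bar b.$$
By symmetry $\kappa(a)=\kappa(1)\bar a$. Thus $\delta(2)=\kappa(1)$ and $\delta(2+2)=6\kappa(1)$, whereas the Leibniz rule gives $\delta(2\cdot2)=4\kappa(1)$. Hence $\kappa=0$. $\square$

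*Proof of Proposition 4.3.1:* We first choose a finite set $\mathcal P_*$ of points with the following property. Every point $P$ lies on three smooth hyperplane sections, pairwise transversal at $P$, each of which is spanned by $P$ and $r-1$ points of $\mathcal P_*$. The property depends only on the reductions. It can be achieved for any one $\bar P$, and it is open in $\bar P$. So $\mathcal P_*$ exists by quasi-compactness.

Let $\mathcal P_0$ be a finite set containing $\mathcal P_*$, the $e_i$, the $Q_j$, and enough points on each of the given curves to determine it. For each $P\in\mathcal P_0$ choose two smooth hyperplane sections through $P$, transversal there, whose reductions pass through $\bar e_0$. Call these the auxiliary curves.

Say that a point $P$ is *small* if all the $u_i(P)$ are defined and lie in $R^\circ$. The reductions of small points fill a $p$-adic neighbourhood of $\bar e_0$ in $X(k)$, and the same is true on each auxiliary curve. By Zariski density we may therefore choose a finite set $\mathcal P_1$ of small points such that:

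- every auxiliary curve is determined by $\mathcal P_1$;
- no nonzero section of the normal bundle of $X$ in $\mathbb P^r$ vanishes at the reductions of all points of $\mathcal P_1$.

The ring $R$ is a filtered union of coordinate rings of models, over number fields, of affine étale neighbourhoods of $s$. Choose one such ring $R'\subset R$ over which $\mathcal X_R\subset\mathbb P^r_R$ has a smooth model, and which contains $u_i(P)$ for all $i$ and all $P\in\mathcal P_1$. Choose a finite set $G\subset R^\circ$ of generators of the $\mathbb Q$-algebra $R'$, containing $0,\pm1$ and these $u_i(P)$.

Let $\Sigma_0$ consist of $\mathcal P_0$, $\mathcal P_1$, the given curves, the auxiliary curves, the $M_j(1)$, and the $V_1(a)$ for $a\in G$. Take a motion of its closure, and let $g$ and $\delta$ be as in Lemma 4.3.3. The derivation $\delta$ extends from $\mathbb Z[G]$ to $R'$. It kills algebraic numbers, so it is a tangent vector to $S$ at $s$. Let $X^\delta\subset\mathbb P^r_{k[\epsilon]}$ be the base change of our model along
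$$R'\longrightarrow k[\epsilon],\qquad a\longmapsto\bar a+\epsilon\,\delta(a).$$

A point $P\in\mathcal P_1$ lies on $V_i(u_i(P))$ for every $i$. Hence $g(\bar P+\epsilon\eta_P)$ is the base change of $P$ along the same map. It therefore lies both on $X^\delta$ and on $g(X_{k[\epsilon]})$. The difference of these two embedded deformations is a normal vector field vanishing at every such $\bar P$. By the choice of $\mathcal P_1$,
$$X^\delta=g(X_{k[\epsilon]}).$$

So the Kodaira–Spencer class of $\delta$ is zero, and $\delta$ vanishes on $R'$. Then $g$ preserves $X_{k[\epsilon]}$. Since $H^0(X,T_X)=0$, the projective vector field defined by $g$ vanishes on $X$. As $X$ is irreducible and spans $\mathbb P^r$, we have $g=1$.

It follows that the motion vanishes on $\mathcal P_1$, on the $M_j(1)$, and on the $V_1(a)$ for $a\in G$. It then vanishes on the auxiliary curves, hence on $\mathcal P_0$, and hence on the given curves. By Lemma 4.3.2 there is a finite configuration $\Sigma\supset\Sigma_0$ with no nonzero motion.

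For each point $P$ of $\Sigma$ adjoin the three hyperplane sections supplied by $\mathcal P_*$. They are determined by $\Sigma$, so the enlarged configuration still has no nonzero motion. We claim that its curves have the required property.

Let $v\in T$ be killed by all the $\ell_t$, and let $P$ be a point of $\Sigma$. By Lemma 4.2.1, a single vector $\eta_P$ induces the values of $v$ at $\bar P$ on the three curves just adjoined. Any other curve through $P$ is transversal to at least two of these, and forms a triple point with them. So $\eta_P$ induces the value of $v$ on that curve too. Thus $(\eta,v)$ is a motion, and $v=0$. $\square$

**Corollary 4.3.4** *After enlarging any finite set of curves, there are triple points $t_1,\dots,t_d$ over $R$ such that $h_{\gamma_0}$ is invertible for $\gamma_0=\gamma_{t_1}+\dots+\gamma_{t_d}$.*

*Proof:* Choose the $t_j$ so that the $\ell_{t_j}$ form a basis of $T^\vee$. By Lemma 4.2.1, $h_{\gamma_0}$ is diagonal with nonzero entries with respect to this basis and its dual. $\square$

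### 4.4 K3 surfaces

We can now prove the first assertion of Theorem 1.0.1. No hypothesis is made here on the Kodaira–Spencer map.

By Lemma 3.3.1 write $\xi=\sum(C_i,f_i)$, where the $C_i$ are smooth hypersurface sections. For each zero or pole $P$ of one of the $f_i$, add to the list a smooth hyperplane section $C_{j(P)}$ through $P$, transversal at $P$ to those $C_i$ which contain $P$. Put
$$\gamma=\sum_{P,i}\mathrm{ord}_P(f_i)\,(P;i,j(P)).$$
Then $D_i(\gamma)$ restricts to $\mathrm{div}(f_i)$ on $C_i$. The divisor $D_{j(P)}(\gamma)$ restricts to zero, because $\sum_i\mathrm{ord}_P(f_i)=0$. So $\gamma$ is principal.

Apply Corollary 4.3.4 to the family $X\to\mathrm{Spec}\,k$. It gives a longer list of curves on $X$ and a sum $\gamma_0$ of triple points with $h_{\gamma_0}$ invertible. The maps $h_\gamma$ and $h_{\gamma_0}$ depend only on $X$ and not on the family. For all but finitely many integers $w$ the map
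$$h_{\gamma+w\gamma_0}=h_\gamma+w\,h_{\gamma_0}$$
is invertible. On $X$ the divisors attached to $\gamma+w\gamma_0$ are the same as those attached to $\gamma$. Apply Proposition 4.1.1 to $\gamma+w\gamma_0$ and the given family, with the functions $f_i$ on the original curves and the function $1$ on the others. The resulting class restricts to $\xi$. $\square$

### 4.5 Passage to abelian surfaces

Let $\mathcal A\to S$ be an abelian scheme of relative dimension two, with fibre $A$ at $s$, and let $\iota$ be multiplication by $-1$. All coefficients in this subsection are rational. It suffices to extend the classes in $CH^2(A,1)$ on which $\iota$ acts by $+1$ or by $-1$.

Let $\pi:\tilde{\mathcal A}\to\mathcal A$ be the blow-up of the $2$-torsion, and let $\varpi:\tilde{\mathcal A}\to\mathcal K$ be the quotient by $\iota$. Then $\mathcal K\to S$ is a smooth projective family of K3 surfaces. If $\xi$ is invariant, extend $\varpi_*\pi^*\xi$ to a class $\Xi$ by Section 4.4. The class $\frac12\pi_*\varpi^*\Xi$ then extends $\xi$.

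For the other classes we use the decomposition $h(A)=\bigoplus h^i(A)$ of the Chow motive (see [Sch], §§4–5). The involution acts on $h^i(A)$ by $(-1)^i$, there is an isomorphism $h^3(A)\cong h^1(A)(-1)$, and $h^1(A)$ is a summand of the motive of a smooth projective curve $C$.

The contribution of $h^3(A)$ to $CH^2(A,1)$ is isomorphic to that of $h^1(A)$ to $CH^1(A,1)=k^\times\otimes\mathbb Q$, which is zero. The group $CH^2(C,1)$ is generated by products of points and constants, so the contribution of $h^1(A)$ is spanned by classes $L\otimes a$. Projecting to the $-1$ eigenspace, we may take $L\in\mathrm{Pic}^0(A)$. Such an $L$ extends over an étale neighbourhood of $s$, because the dual abelian scheme is smooth. This completes the proof of Theorem 1.0.1. $\square$

## 5 Application to Normal Functions

In this section the family $\mathcal X\to S$ of K3 surfaces is complete at $s$. We fix algebraic local coordinates $\tau=(\tau_1,\dots,\tau_{19})$ centred at $s$. Then $\omega$ and the $\nabla_{\partial/\partial\tau_i}\omega$ span the primitive part of $F^1H^2$ near $s$.

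### 5.1 Small triangles

Let $t$ be a triple point on $X$, as in Section 4.2. For $b\in B(\mathbb C)$ near $b_0$, join $P_{31}$ to $P_{12}$ by a short path in $\mathcal C_{1,b}$. Continue to $P_{23}$ in $\mathcal C_{2,b}$, and return to $P_{31}$ in $\mathcal C_{3,b}$. Let $I_t(b)$ be the integral of $\omega$ over a small disc bounding this loop. It does not depend on the choices, since $\omega$ is closed on the fibres and vanishes on curves.

Take local equations $x,y$ of $\mathcal C_1,\mathcal C_2$ as relative coordinates. An equation of $\mathcal C_3$ has the form
$$\lambda_t+c_1x+c_2y+(\text{terms of higher order in }x,y),$$
where the coefficients are functions on $B$, $\lambda_t(b_0)=0$, and $c_1,c_2$ are units. The three curves are concurrent near $P$ where $\lambda_t=0$. Substituting $x=\lambda_tx'$, $y=\lambda_ty'$ and integrating term by term, we find
$$I_t=\lambda_t^2\,U_t,\qquad U_t\in\widehat{\mathcal O}_{B,b_0}^{\,\times}. \tag{5}$$
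Indeed, at $b_0$ the rescaled integral is that of a nonzero constant form over the triangle bounded by $x'=0$, $y'=0$ and $1+c_1x'+c_2y'=0$. In particular the Taylor coefficients of $I_t$ lie in $k$.

**Lemma 5.1.1** *Let $\gamma=\sum m_t\gamma_t$ be a combination of triple points with $h_\gamma$ invertible. Let $\Xi$ be the class given by Proposition 4.1.1 with all $f_i=1$. Then $\Xi$ restricts to zero on $X$, and*
$$\rho(\Xi)=\sum m_tI_t|_{S'}.$$

*Proof:* The first assertion is clear. Let $b\in S'(\mathbb C)$ be close to $b_0$, and let $\alpha_i$ be the chain on $\mathcal C_{i,b}$ attached to $F_i$ as in (3). Let $\alpha_i'$ be the sum, with multiplicities $m_t$, of the short paths lying on $\mathcal C_{i,b}$. Both chains have boundary $D_i(\gamma)$.

By Abel's theorem every holomorphic $1$-form has integral zero over $\alpha_i$. The integrals of a basis of such forms over $\alpha_i'$ tend to zero as $b\to b_0$. The period lattices are uniformly discrete near $b_0$, so $\alpha_i-\alpha_i'$ is a boundary in $\mathcal C_{i,b}$. We may therefore take $\Gamma$ in (3) to consist of the small discs and of chains lying in the curves.

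It follows that the value of $\rho(\Xi)-\sum m_tI_t$ at each point is a period. Since $H_2(X,\mathbb Z)$ is countable, this holomorphic function is $\int_\kappa\omega$ for one fixed class $\kappa$. By (4) and (5) it vanishes to order at least two at $s$. So $\kappa$ annihilates the primitive part of $F^1H^2(X)$. Being real, it annihilates all the primitive cohomology. It is thus a multiple of the polarisation, and $\int_\kappa\omega$ is identically zero. $\square$

### 5.2 Prescribed Taylor expansions

Fix $n\ge2$. Let $\mathcal N\subset\mathfrak m^2/\mathfrak m^n$ be the $\mathbb Q$-span of the germs $\rho(\Xi)$ in Lemma 5.1.1, for all lists of curves and all $\gamma$. Finitely many étale neighbourhoods have a common refinement, so Theorem 1.0.2 will follow once we show that $\mathcal N=\mathfrak m^2/\mathfrak m^n$.

Let $R$ be as in Section 4.3. Fix linear forms $l_1,l_2,l_3$ over $R$ which define smooth curves with a triple point over $R$, and a linear form $l_0$ which is a unit at that point. For $\lambda$ in the maximal ideal of $R$, consider the three curves
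$$l_1=0,\qquad l_2=0,\qquad l_3+\lambda l_0=0. \tag{6}$$
Their reductions have a triple point $t$. By (5) the value of $I_t$ on them is
$$\Phi(\lambda)=\lambda^2\,U(\lambda,\tau),$$
where $U$ is a fixed power series over $k$ with $U(0,0)\neq0$.

**Proposition 5.2.1**
*For every such $\lambda$, the class of $\Phi(\lambda)$ lies in $\mathcal N$.*

*Proof:* Apply Corollary 4.3.4 to the curves (6). We obtain a list of curves over $R$, that is, a section $\beta$ of $B$ over $R$, and a sum $\gamma_0=\sum\gamma_{t_j}$ of triple points over $R$ with $h_{\gamma_0}$ invertible. Choose coordinates $z=(z_1,\dots,z_d)$ along the fibres of $B$ which vanish on $\beta$.

Using the formal logarithm of $J$, write $\sigma_{\gamma_0}$ and $\sigma_{\gamma_t}$ as vectors $\Psi_0(z,\tau)$ and $\Psi_t(z,\tau)$ of power series without constant term. Put $I_0=\sum I_{t_j}$. The $t_j$ remain triple points along $\beta$, so
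$$\Psi_0(0,\tau)=0,\qquad I_0\in(z_1,\dots,z_d)^2. \tag{7}$$

Let $y$ be a variable and put $\Delta(y)=\det(h_{\gamma_0}+y\,h_{\gamma_t})$, so that $\Delta(0)\ne0$. By the formal implicit function theorem the equation
$$\Psi_0(z,\tau)+y\,\Psi_t(z,\tau)=0$$
has a unique solution $z(y,\tau)$ with entries in $k[y,\Delta^{-1}][[\tau]]$ and $z(y,0)=0$. By (7) and uniqueness, $z(0,\tau)=0$. Using (7) again, we see that
$$\Theta(y,\tau)=I_t(z(y,\tau),\tau)+y^{-1}I_0(z(y,\tau),\tau)$$
lies in $k[y,\Delta^{-1}][[\tau]]$, and that $\Theta(0,\tau)=\Phi(\lambda)$.

Let $w$ be a nonzero integer with $\Delta(1/w)\ne0$. Then $z(1/w,\tau)$ parametrises the zero scheme of $\sigma_{\gamma_t+w\gamma_0}$. By Lemma 5.1.1, $\Theta(1/w,\tau)$ lies in $\mathcal N$.

Modulo $\mathfrak m^n$, $\Theta$ is a rational function of $y$ with coefficients in a number field. Multiplying by the conjugates of its denominator, we may take that denominator to lie in $\mathbb Q[y]$ and to be nonzero at $0$. Let $\chi$ be a $\mathbb Q$-linear functional on $\mathfrak m^2/\mathfrak m^n$ which kills $\mathcal N$. On rational values of $y$, $\chi(\Theta)$ is given by an element of $\mathbb Q(y)$ which is regular at $0$. It has infinitely many zeros, so it vanishes at $0$. As this holds for every $\chi$, we have $\Phi(\lambda)\in\mathcal N$. $\square$

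*Proof of Theorem 1.0.2:* Let $j\ge1$, and let $x,x'\in R$ have images in $\mathfrak m$ and $\mathfrak m^j$ respectively. Then $\mathcal N$ contains the class of
$$\Phi(x+x')-\Phi(x-x')=4xx'\,U(x+x',\tau)+(x-x')^2\big(U(x+x',\tau)-U(x-x',\tau)\big).$$
This is congruent to $4U(0,0)\,xx'$ modulo $\mathfrak m^{j+2}$. Such products generate $\mathfrak m^{j+1}/\mathfrak m^{j+2}$ additively. Descending induction on $j$ gives $\mathcal N=\mathfrak m^2/\mathfrak m^n$. $\square$

### 5.3 Remarks on the hypotheses

The restriction to algebraic numbers in Theorem 1.0.1 cannot be removed. In fact the property of being deformable characterises them.

**Proposition 5.3.1**
*Let $L$ be a line bundle on $X$ whose class is not proportional to the polarisation, and let $a\in\mathbb C^\times$. Then $L\otimes a\in CH^2(X_{\mathbb C},1)$ extends over an étale neighbourhood of $s$ in $S_{\mathbb C}$ if and only if $a$ is algebraic.*

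*Proof:* One direction is Theorem 1.0.1. Conversely, suppose that an extension exists. All the data are defined over a finitely generated smooth $k$-subalgebra of $\mathbb C$ containing $a^{\pm1}$. Let $Y$ be its spectrum. We obtain a scheme étale over $S\times Y$, a section of it above $\{s\}\times Y$, and a class $\Xi$ whose restriction along this section is $L\otimes a$.

Work in an analytic neighbourhood of a point of the section. Let $\tilde\nu$ be a lift of the regulator of $\Xi$, and put $W=\langle\tilde\nu,\omega\rangle$. The surface and the form $\omega$ are constant along $Y$, so by (4) the function $W$ depends only on $\tau$. By (4) again, the same is true of
$$\langle\tilde\nu,\nabla_{\partial/\partial\tau_i}\omega\rangle=\partial W/\partial\tau_i.$$
Along $\{s\}\times Y$ the left side is, up to an additive constant,
$$\pm\frac{\log a}{2\pi i}\,\langle c_1(L),\nabla_{\partial/\partial\tau_i}\omega\rangle.$$
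The last pairing is nonzero for some $i$, because $c_1(L)$ has nonzero primitive part. Hence $a$ is constant on $Y$, which means that $a\in k$. $\square$

**Remark 5.3.2** Theorem 1.0.1 also fails for the family of all smooth surfaces of degree $d\ge5$ in $\mathbb P^3$. Müller-Stach [MS] proves that on a very general such surface the regulator of every class is torsion, modulo the regulators of the classes $\mathcal O(1)\otimes a$. So the primitive part of the regulator of any class over an étale neighbourhood is torsion at very general points, and hence everywhere. Now take a smooth surface of degree $d$ over $k$ containing a line $L$. The primitive part of the regulator of $L\otimes2$ is a nonzero purely imaginary multiple of a real $(1,1)$-class. It is not torsion, so $L\otimes2$ does not extend.
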